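\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\eps}{\varepsilon}
\newcommand{\Ot}{\tilde{O}}
\newcommand{\inn}{^{\mathrm{in}}}
\newcommand{\out}{^{\mathrm{out}}}

\begin{document}

\title{A Deterministic Strongly Polynomial Algorithm for Linear Systems with
Two Variables per Inequality in $\Ot(mn^{5/4})$ Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a deterministic algorithm that solves a system of $m$ linear inequalities in $n$
variables with at most two variables per inequality (2VPI), or decides that it is infeasible.
The algorithm is strongly polynomial and uses $\Ot(mn^{5/4})$ arithmetic operations.
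The best deterministic strongly polynomial bound had been $O(mn^2\log m)$ since the 1994 paper
of Hochbaum and Naor. The main new component is a deterministic method for comparing many values
with the coordinates of an unknown greatest solution, a task for which Cohen and Megiddo used
random sampling.
\end{abstract}

\section{Introduction}\label{sec:intro}

Linear systems with two variables per inequality (2VPI) have been studied for more than forty
years~\cite{AS80,Shostak81,Megiddo83,CM94,HN94,DKNV21,Karczmarz22}. They generalize the
difference constraints that describe shortest paths, they capture deterministic Markov decision
processes, and they are the setting in which Megiddo~\cite{Megiddo83} introduced strongly
polynomial algorithms. This paper is about the feasibility problem: find a solution of a given
2VPI system, or decide that there is none.

Hochbaum and Naor~\cite{HN94} solved this problem deterministically in $O(mn^2\log m)$ time.
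To our knowledge, every faster strongly polynomial algorithm has been randomized
(see Section~\ref{sec:prior}). This is so even for deterministic Markov decision processes with
nonuniform discounts, for which Madani, Thorup and Zwick~\cite{MTZ10} asked for an $o(mn^2)$
bound. We show that randomness is not needed to get below $mn^2$. Our algorithm is deterministic
and runs in $O(mn^{5/4}\log^5 m)$ time on every 2VPI system.

Section~\ref{sec:outline} gives an overview. The algorithm inserts the inequalities in batches
and maintains the least and the greatest solution of the current system. After each batch it has
to compare a given value for every variable with the new greatest solution, before that solution
is known. Cohen and Megiddo~\cite{CM94} call this \emph{locating} the values. Our main
contribution is a deterministic method for doing so, described in Section~\ref{sec:locate}.
Section~\ref{sec:trees} recovers the greatest solution from a few such queries by adapting the
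recent parallel shortest path algorithm of Lifshitz~\cite{Lifshitz26}.

\subsection{The Model of Computation}\label{sec:model}

The input has $n$ real variables and $m\ge 2$ weak inequalities, each with one or two nonzero
coefficients. Every variable occurs in some inequality, so $n\le 2m$. Additions, subtractions,
multiplications, divisions and comparisons take unit time. An algorithm is \emph{strongly
polynomial} if its running time is polynomial in $n$ and $m$ and, on rational input, all numbers
it computes have bit length polynomial in that of the input. The notation $\Ot(\cdot)$ hides
powers of $\log m$.

A system is \emph{monotone} if each inequality has at most one positive and at most one negative
coefficient. An important example comes from a \emph{deterministic Markov decision process}
(DMDP) with $n$ states and $m$ actions. An action $e$ leads from a state $u$ to a state $v$, and
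it has a cost $w_e$ and a discount $\lambda_e\in(0,1)$. Every state has an action. The optimal
costs form the greatest solution of the monotone system $x_u\le w_e+\lambda_e x_v$, and a policy
is optimal if its actions hold with equality at this solution (see~\cite{MTZ10,Karczmarz22}).

\subsection{Prior Work}\label{sec:prior}

{\bf Deterministic Algorithms.}
Shostak~\cite{Shostak81} characterized feasibility by the paths and cycles of the constraint
graph. Aspvall and Shiloach~\cite{AS80} gave a weakly polynomial algorithm, and a procedure that
locates one value in $O(mn)$ time is attributed to them. Megiddo~\cite{Megiddo83} obtained the
first strongly polynomial bound, $O(mn^3\log m)$. It was lowered to $O(mn^2(\log m+\log^2 n))$
in~\cite{CM94} and to $O(mn^2\log m)$ in~\cite{HN94}. Both algorithms locate values one variable
at a time. Dadush, Koh, Natura and V\'egh~\cite{DKNV21} gave an $O(m^2n^2)$ algorithm based on
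Newton's method. Following Madani~\cite{Madani02}, they admit the variables one by one, and our
batches are a coarser version of this scheme.

{\bf Randomized Algorithms.}
Cohen and Megiddo~\cite{CM94} showed how to locate one value for every variable in $\Ot(mn)$
expected time in total, and this gave an $\Ot(mn+n^3)$ algorithm.
Karczmarz~\cite{Karczmarz22} improved the expected time to $\Ot(mn+n^{3/2}m^{3/4})$, which
answered the question of~\cite{MTZ10} for randomized algorithms. For $m=O(n)$ our deterministic
bound equals his. He also observed that the method of~\cite{CM94} can be viewed as a randomized
reduction to parallel all-pairs shortest paths. Lifshitz~\cite{Lifshitz26} has now solved that
problem with $\Ot(mn)$ work and polylogarithmic depth. Together these point to an expected time
of $\Ot(mn)$, which our deterministic bound does not reach.

{\bf Related Problems.}
DMDPs in which all discounts are equal can be solved in $O(mn)$ time~\cite{MTZ10}. Optimizing a
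general linear objective over a 2VPI system was shown to take strongly polynomial time
in~\cite{DKNOV24}, by an interior point method.

\section{Overview of the 2VPI Algorithm}\label{sec:outline}

We identify a monotone system with a directed multigraph $G$ whose vertices are the variables.
An edge $e=(u,v)$ stands for the inequality
\[
 f_e(x_u)\le x_v,\qquad\text{where } f_e(y)=\gamma_e y+c_e \text{ and } \gamma_e>0 .
\]
A bound $x_v\le\beta$ is a loop with map $2y-\beta$, and a bound $x_v\ge\beta$ is a loop with map
$(y+\beta)/2$. For a walk $W=e_1\cdots e_k$ we let $f_W=f_{e_k}\circ\cdots\circ f_{e_1}$ and write
$f_W(y)=\gamma_Wy+c_W$. The slope $\gamma_W$ is the \emph{gain} of $W$. All these maps are
strictly increasing.

To avoid unbounded and degenerate systems, we let the variables range over the ordered field
$\mathbb{R}(\eps)$, where $\eps$ is a positive infinitesimal. Gains will always be real. Let $L$ be
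the set of real linear combinations of $\eps^{-1}$, $1$ and $\eps$. Every value we store lies in
$L+\mathbb{R}\eps^2$. It is kept as a list of four real coefficients, and these lists are compared
lexicographically, so each operation still takes constant time.

\begin{definition}[{\bf Regular System}]
A monotone system is \emph{regular} if every $c_e$ lies in $L$, every vertex $v$ has the two
\emph{box loops} expressing $-1/\eps\le x_v\le 1/\eps$, and some point satisfies all the
inequalities strictly.
\end{definition}

The solutions of a regular system form a nonempty bounded polyhedron, so each coordinate attains
its minimum and its maximum (by Fourier--Motzkin elimination, over any ordered field). The
solutions are closed under coordinatewise minimum and maximum. Hence there is a least solution and
a greatest solution. They differ in every coordinate, because a strict solution can be moved
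slightly in any coordinate.

We denote the greatest solution of $G$ by $x^*$. An edge $e=(u,v)$ is \emph{tight} if
$f_e(x^*_u)=x^*_v$, and a walk is tight if all its edges are. For every walk $W$ from $u$ to $v$,
\begin{equation}\label{eq:walk}
 f_W(x^*_u)\le x^*_v,\qquad\text{with equality if and only if $W$ is tight.}
\end{equation}

\begin{lemma}\label{lem:tight}
In a regular system:\\
(a) every vertex has a tight outgoing edge;\\
(b) every nonempty tight closed walk has gain greater than $1$;\\
(c) every coordinate of $x^*$ lies in $L$.
\end{lemma}

\begin{proof}
(a) If $u$ had no tight outgoing edge, we could increase $x^*_u$ slightly and keep a solution.

(b) Let $C$ be such a walk at $u$, and let $x$ be a strict solution. Then $f_C(x^*_u)=x^*_u$ and
$f_C(x_u)<x_u$, so $\gamma_C(x^*_u-x_u)>x^*_u-x_u\ge 0$.

(c) By (a), a tight path $Q$ leads from any vertex $u$ to a vertex on a tight cycle $C$. By (b),
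$x^*_u=f_Q^{-1}(c_C/(1-\gamma_C))$, which is in $L$.
\end{proof}

Algorithm~\ref{alg:main} is our overall algorithm. We analyze it first for feasible input, and
deal with infeasible input in the proof of Theorem~\ref{thm:main}.

\begin{algorithm}[H]
\caption{Main Algorithm}\label{alg:main}
\begin{algorithmic}[1]
\State If the input is not monotone, convert it to a monotone system. Call the monotone system
 $S$.\label{st:mono}
\State Split each vertex $v$ of $S$ into $v\inn$ and $v\out$, and redirect each edge $(u,v)$ to
 $(u\out,v\inn)$. Add a \emph{link edge} $(v\inn,v\out)$ with the identity map for each $v$.
 Subtract $\eps$ from every $c_e$, and then add the box loops.\label{st:split}
\State Let $B$ be this system without its link edges. Compute the least solution $a$ and the
 greatest solution $b$ of $B$.\label{st:init}
\State Divide the link edges into $O(n^{1/4})$ batches of at most $p=\lceil n^{3/4}\rceil$ edges.
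 {\bf For each} batch $N$ in turn: replace $B$ by $B\cup N$ and update $a$ and $b$.\label{st:batch}
\State Read off a real solution of $S$ from $b$, and from it a solution of the
 input.\label{st:extract}
\end{algorithmic}
\end{algorithm}

Step~\ref{st:mono} is a standard reduction~\cite{ERW89,HMNT93}. Write each inequality as
$\mu\ell+\nu\ell'\le\delta$, where $\mu,\nu>0$ and $\ell,\ell'$ are literals $\pm x_v$, possibly
equal. Introduce a variable $y_\ell$ for each literal, and replace the inequality by
$\mu y_\ell-\nu y_{-\ell'}\le\delta$ and $\nu y_{\ell'}-\mu y_{-\ell}\le\delta$. A solution of the
input gives the solution $y_\ell=\ell$. Conversely, adding the two new inequalities shows that a
solution $y$ gives the solution $x_v=(y_{x_v}-y_{-x_v})/2$.

In Step~\ref{st:init}, every edge other than a box loop goes from an out-vertex to an in-vertex.
So $b$ equals $1/\eps$ at the in-vertices. At an out-vertex it is the minimum of $1/\eps$ and the
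values $f_e^{-1}(1/\eps)$ over the edges $e$ to in-vertices. The vector $a$ is found
symmetrically. Thus Steps~\ref{st:mono}--\ref{st:init} take $O(m)$ time.

\begin{lemma}\label{lem:extract}
Suppose that $S$ has a real solution. Then $B$ is regular throughout Algorithm~\ref{alg:main}.
From the final vector $b$ we can compute, in $O(m)$ time, a real solution of $S$ and the supremum
of each variable over all real solutions of $S$.
\end{lemma}

\begin{proof}
Let $x$ be a real solution of $S$, and give both copies of each $v$ the value $x_v$. This
satisfies every inequality of Step~\ref{st:split} strictly. Hence $B$ is always regular, and at the
end $x_v\le b_{v\inn}$.

Write $b_{v\inn}=\alpha_v/\eps+\beta_v+\eta_v\eps$ with real coefficients. For an edge $e=(u,v)$ of
$S$, its redirected copy and the link edge of $u$ together give
$\gamma_e b_{u\inn}+c_e\le b_{v\inn}+(1+\gamma_e)\eps$, where $c_e$ is the constant in $S$. So
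$(\gamma_e\alpha_u,\ \gamma_e\beta_u+c_e)\le(\alpha_v,\beta_v)$ lexicographically. It follows that
$\lambda\alpha+\beta$ solves $S$ for every real $\lambda$ that is at least
$(\gamma_e\beta_u+c_e-\beta_v)/(\alpha_v-\gamma_e\alpha_u)$ for all edges with
$\alpha_v>\gamma_e\alpha_u$.

Since $x_v\le b_{v\inn}$ for every real solution $x$, we have $\alpha_v\ge0$, and $x_v\le\beta_v$ if
$\alpha_v=0$. The supremum of $x_v$ is therefore $\beta_v$ if $\alpha_v=0$, and $+\infty$ otherwise.
\end{proof}

It remains to implement Step~\ref{st:batch}. We do this through the following kind of query.

\begin{definition}[{\bf Location Query}]
A value $y$ at a vertex $v$ is \emph{high} if $y>x^*_v$, and \emph{low} otherwise. A \emph{location
query} specifies at most one value at each vertex and asks which of these values are high.
\end{definition}

By~\eqref{eq:walk}, every walk maps low values to low values, and a tight walk maps high values to
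high values. The next two lemmas are proved in Sections~\ref{sec:locate} and~\ref{sec:trees}. In
them and in their proofs, $n$ and $m$ are the numbers of vertices and edges of $G$, and $m\ge 2n$
because of the box loops.

\begin{lemma}\label{lem:locate}
Let $B$ and $G=B\cup N$ be regular systems on the same vertices, where $|N|\le p\le n$. Given the
least and the greatest solution of $B$, a location query for $G$ can be answered deterministically
in $O(m(n+p^{4/3})\log^2 m)$ time.
\end{lemma}

\begin{lemma}\label{lem:solve}
The greatest solution of a regular system $G$ can be computed deterministically with
$O(\log^3 m)$ location queries and $O(mn\log^3 m)$ additional time.
\end{lemma}

The choice $p=\lceil n^{3/4}\rceil$ balances the two terms in Lemma~\ref{lem:locate} and gives our
main result.

\begin{theorem}\label{thm:main}
There is a deterministic strongly polynomial algorithm that finds a solution of a 2VPI system, or
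decides that it has none, in $O(mn^{5/4}\log^5 m)$ time. For a feasible monotone system it also
finds the supremum of every variable. In particular, it finds the optimal costs and an optimal
policy of any DMDP within this time.
\end{theorem}

\begin{proof}
Suppose that the input is feasible. All systems in Step~\ref{st:batch} are then regular and have
$O(n)$ vertices and $O(m)$ edges. Since $p^{4/3}=O(n)$, Lemmas~\ref{lem:locate}
and~\ref{lem:solve} give the greatest solution of $B\cup N$ in $O(mn\log^5m)$ time. For the least
solution we negate all variables. This turns $e=(u,v)$ into an edge $(v,u)$ with map
$(y+c_e)/\gamma_e$, preserves regularity, and gives $B$ the extreme solutions $-b$ and $-a$. So the
same lemmas apply. There are $O(n^{1/4})$ batches, and Lemma~\ref{lem:extract} gives the output.

On arbitrary input, we run the algorithm up to this time bound and check its output against the
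input. If it does not finish, attempts an undefined operation, or fails the check, then the input
is infeasible.

Finally we bound the bit lengths. Whatever the answers to its queries, the algorithm of
Section~\ref{sec:trees} obtains each output coordinate from the fixed point of a closed walk with
$O(n)$ edges by applying $O(n)$ inverse edge maps. So $a$ and $b$ have a polynomial bit length that
does not grow from batch to batch. Each queried value is the crossing point of the maps of two
walks with $O(n)$ edges, possibly increased by $\eps^2$. Each value in Section~\ref{sec:locate}
comes from a queried value, or from a coordinate of $a$ or $b$, through polynomially many edge maps
or their inverses. Every other number is a coefficient of a walk of polynomial length, or results
from a constant number of operations on the numbers above. None of this depends on feasibility.
\end{proof}

\section{Locating Values Deterministically}\label{sec:locate}

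In this section we prove Lemma~\ref{lem:locate}. Let $a$ and $b$ be the least and the greatest
solution of $B$. The greatest solution $x^*$ of $G=B\cup N$ also solves $B$, so $a\le x^*\le b$.
We call the tails of the edges in $N$ \emph{ports}. There are at most $p$ ports. Most of the work
goes into locating values at the ports, and Section~\ref{sec:allvertices} extends this to all
vertices.

A single value can be located as in~\cite{AS80}, by pushing it along the edges until a
contradiction appears or is ruled out. We will see that $a$ and $b$ allow us to push values
through all of $B$ with one run of Dijkstra's algorithm. One value then costs $\Ot(pm)$ time, and
locating $p$ values separately costs $\Ot(p^2m)$.

To do better, we push all the values together and keep only the $K$ largest at each port. Two
observations make this work. First, if a high value is ever discarded, then the $K$ values that
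displaced it are also high, so detecting the mistake settles $K$ of the queries at once. Second, a
high value that has been pushed for $t$ steps without a contradiction occupies more than $t$
ports. The ports have only $pK$ places in total, so this can happen to fewer than half of the
values once $t$ is about $2K$. With $p$ values, the mistakes cost $\Ot((p/K)\cdot pm)$ time and the
pushing costs $\Ot(K\cdot Km)$ time. Both are $\Ot(mp^{4/3})$ for $K=p^{2/3}$.

We now set up the terms we need. A \emph{hop} is a walk in $G$ from a port to a port in which no
edge after the first belongs to $N$. The empty walk at a port is a hop. The \emph{ceiling} of a
port $s$ is
\[
 h_s=\min\Bigl\{b_s,\ \min_{e=(s,v)\in G} f_e^{-1}(b_v)\Bigr\}.
\]
Since $x^*\le b$ solves $G$, we have $x^*_s\le h_s$. So any value above the ceiling is high.

\begin{lemma}\label{lem:hop}
If $s$ is a port with $x^*_s<h_s$, then some nonempty tight hop starts at $s$.
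\end{lemma}

\begin{proof}
Fix a tight outgoing edge at every vertex and follow these edges from $s$. Let $e=(s,v)$ be the
first one. If the walk ever arrives at a port, then its part up to the first arrival is the
required hop. Otherwise it continues from $v$ along a tight path $Q$ in $B$ to a vertex $w$ on a
tight cycle $C$ in $B$. We have $f_C(b_w)\le b_w$, $f_C(x^*_w)=x^*_w$ and $\gamma_C>1$, so
$b_w\le x^*_w$. Then $f_Q(b_v)\le b_w\le f_Q(x^*_v)$, so $b_v\le x^*_v$. This gives
$h_s\le f_e^{-1}(x^*_v)=x^*_s$, contrary to the assumption.
\end{proof}

A \emph{token} is a triple $(i,s,y)$ consisting of a label $i$, a port $s$ and a value $y$. It is
high if $y>x^*_s$. A \emph{state} of capacity $K$ is a set of tokens with at most $K$ tokens at each
port, no two of them with the same label. A port with $K$ tokens is \emph{full}. For each hop $W$
from $s$ to $s'$, a token $(i,s,y)$ makes the \emph{offer} $(i,s',f_W(y))$.

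A \emph{step} (Section~\ref{sec:helpers}) replaces a state with a new state chosen from its offers.
An offer $(i,s',y')$ is \emph{met} if the new state has a token with label $i$ at $s'$ of value at
least $y'$. The step is \emph{safe} if every high offer is met. Each token is the image of an
initial token with the same label under a walk. We call that initial token its \emph{root}. Thus
the root of a high token is high.

\subsection{The Location Algorithm for Ports}\label{sec:ports}

Suppose we are given a value $\xi_i$ at each port $i$ of some set. Values above their ceilings are
high, and we set them aside. Algorithm~\ref{alg:halve} decides more than half of the others. It
uses the port $i$ as a label, and declaring label $i$ high or low means answering the query for
$\xi_i$. It relies on three helper algorithms from the next subsection:
\begin{itemize}
\item A \emph{step} takes $O(Km\log m)$ time. It is safe unless it fills some port with $K$ high
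 tokens (Lemma~\ref{lem:step}).
\item The \emph{cycle check} reports only high tokens. After $t$ safe steps, it reports a token of
 every remaining label that has a high initial token and holds at most $t$ tokens
 (Lemma~\ref{lem:cycle}).
\item {\sc Test} takes at most one value per port. In $O(pm\log m)$ time it returns a port whose
 value is high, or says correctly that there is none (Lemma~\ref{lem:test}).
\end{itemize}

\begin{algorithm}[H]
\caption{{\sc Locate-Half}}\label{alg:halve}
Input: a set $I$ of $q\ge1$ ports, and a value $\xi_i\le h_i$ for each $i\in I$
\begin{algorithmic}[1]
\State $K\gets\lceil q^{2/3}\rceil$;\quad $\tau\gets\lceil p/K\rceil$;\quad
 $R\gets\lceil 2K^2/q\rceil$;\quad $t\gets R\tau$
\State start with the state $\{(i,i,\xi_i): i\in I\}$, of capacity $K$
\While{fewer than $R$ runs have been accepted}
 \State save the state, and make every $z_s$ undefined
 \For{$\tau$ iterations} \Comment{one \emph{run}}
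  \State perform a step
  \For{each full port $s$, with smallest value $y$}
   \If{$z_s$ is undefined or $z_s<y$}
    \State $z_s\gets y$, and record the $K$ labels at $s$ as the \emph{witnesses} of
     $z_s$\label{st:cap}
   \EndIf
  \EndFor
  \State declare high each label with a token above a ceiling, and remove its
   tokens\label{st:ceil}
 \EndFor
 \If{{\sc Test}$(z)$ finds no high value}
  \State accept the run
 \Else \Comment{reject the run}
  \State declare high the witnesses of $z_s$, where $s$ is the port returned\label{st:kill}
  \State restore the saved state, and remove the tokens of all labels declared high
 \EndIf
\EndWhile
\State run the cycle check, and declare high the label of each reported token\label{st:check}
\State declare low each undeclared label that holds at most $t$ tokens\label{st:low}
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:halve}
Algorithm~\ref{alg:halve} makes only correct declarations, leaves fewer than $q/2$ labels
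undeclared, and runs in $O(mp\,q^{1/3}\log m)$ time.
\end{lemma}

\begin{proof}
A label that is declared in line~\ref{st:ceil} or line~\ref{st:check} has had a high token. In
line~\ref{st:kill} the value $z_s$ is high, and each witness had a token of value at least $z_s$ at
$s$. In all three cases the root $(i,i,\xi_i)$ of that token is high, so the declaration is correct.

In an accepted run every defined $z_s$ is low. By line~\ref{st:cap}, no step of that run filled a
port with $K$ high tokens, so all its steps were safe. Now take a label that is never declared
high. Rejected runs and the removal of other labels leave its tokens unchanged. Its history
therefore consists of the $t$ safe steps of the accepted runs. By Lemma~\ref{lem:cycle},
line~\ref{st:low} is correct.

The final state has at most $pK$ tokens, and each undeclared label holds more than $t$ of them.
Since $t\ge(2K^2/q)(p/K)=2pK/q$, fewer than $q/2$ labels are undeclared.

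The $K$ witnesses in a rejected run are distinct, and they were undeclared when the run began.
Hence at most $q/K\le q^{1/3}$ runs are rejected, and $R=O(q^{1/3})$ runs are accepted. We have
$K\le q\le p$, and so $\tau K\le 2p$. Thus each run, including its test, takes $O(pm\log m)$ time.
The cycle check takes $O(pKt)=O(p^2q^{1/3})$ time, and $p\le m$.
\end{proof}

We repeat Algorithm~\ref{alg:halve} on the undeclared labels until none is left. The running times
are bounded by a geometric series, which proves the following.

\begin{lemma}\label{lem:ports}
A location query with values only at ports can be answered in $O(mp^{4/3}\log m)$ time.
\end{lemma}

\subsection{Algorithms for Advancing and Testing Tokens}\label{sec:helpers}

We first show how to push values through $B$. For difference constraints, a single feasible
solution can be used to reweight the edges so that Dijkstra's algorithm
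applies~\cite{Johnson77}. With arbitrary gains we use two solutions. Recall that $a_v<b_v$ for all
$v$. The \emph{height} of a value $y$ at a vertex $v$ is $(y-a_v)/(b_v-a_v)$. Two heights can be
compared in constant time by cross-multiplying.

\begin{lemma}\label{lem:height}
Let $e=(u,v)\in B$ and $a_u\le y\le b_u$. The height of $f_e(y)$ at $v$ is at most the height of
$y$ at $u$.
\end{lemma}

\begin{proof}
Let $\theta\in[0,1]$ be the height of $y$ at $u$. By convexity, $a+\theta(b-a)$ solves $B$. Its
coordinate at $u$ is $y$, so $f_e(y)\le a_v+\theta(b_v-a_v)$.
\end{proof}

Algorithm~\ref{alg:spread} is the familiar variant of Dijkstra's algorithm that finds the $K$
nearest sources of every vertex, with heights as keys.

\begin{algorithm}[H]
\caption{{\sc Spread}}\label{alg:spread}
Input: a capacity $K\le m$, and $O(Km)$ \emph{seeds} $(i,v,y)$ with label $i$, vertex $v$ and value
$y\le b_v$
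\begin{algorithmic}[1]
\State insert every seed $(i,v,y)$ with $y\ge a_v$ into a heap
\While{the heap is not empty}
 \State extract a triple $(i,u,y)$ of maximum height
 \If{$u$ has kept fewer than $K$ triples, and none with label $i$}
  \State $u$ keeps $(i,u,y)$
  \State {\bf for each} $e=(u,w)\in B$ with $f_e(y)\ge a_w$: insert $(i,w,f_e(y))$
 \EndIf
\EndWhile
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:spread}
Algorithm~\ref{alg:spread} runs in $O(Km\log m)$ time and has the following properties.\\
(a) Each kept triple is $(i,w,f_Q(y))$ for a seed $(i,v,y)$ and a simple path $Q$ from $v$ to $w$
in $B$.\\
(b) Let $(i,v,y)$ be a seed, and let $Q$ be a walk from $v$ to $w$ in $B$ with $f_Q(y)\ge a_w$. Then
$w$ keeps a triple with label $i$ and value at least $f_Q(y)$, or it keeps $K$ triples with values
at least $f_Q(y)$.
\end{lemma}

\begin{proof}
Each edge causes at most $K$ insertions, which gives the time bound. Part (a) holds because a
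vertex keeps each label at most once. By Lemma~\ref{lem:height}, all inserted triples have height
in $[0,1]$, and they are extracted in order of nonincreasing height. So when an inserted triple
$(j,w,y')$ is extracted, everything $w$ has kept so far has value at least $y'$. Therefore:
\begin{quote}
$(*)$\quad if $(j,w,y')$ is inserted, then $w$ keeps label $j$ with value at least $y'$, or it keeps
$K$ triples with values at least $y'$.
\end{quote}
We prove (b) by induction on the length of $Q$. If $Q$ is empty, it is $(*)$. Otherwise let
$Q=Q'e$ with $e=(u,w)$. From $f_Q(y)\ge a_w\ge f_e(a_u)$ we get $f_{Q'}(y)\ge a_u$, so the induction
hypothesis applies to $Q'$. Each triple that $u$ keeps with value at least $f_{Q'}(y)$ causes an
insertion at $w$ with value at least $f_Q(y)$. Either one of these insertions has label $i$, or $K$
of them have distinct labels. In both cases $(*)$ gives (b).
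\end{proof}

\paragraph{A step.}
A step applies to a state in which no token is above its ceiling. For each token $(i,s,y)$ we
create the seed $(i,s,y)$, and a seed $(i,v,f_e(y))$ for each $e=(s,v)\in N$. There are at most
$2Kp$ seeds, and by the definition of $h_s$ none of them exceeds $b$ at its vertex. We run
{\sc Spread}, and the triples kept at the ports form the new state.

A triple that was also in the old state counts as the same token as before. Any other triple is
\emph{born} in this step. By Lemma~\ref{lem:spread}(a) it is an offer of an old token, which we
call its \emph{parent}. We store the parent and the gain of the hop with the new token; both are
carried along during {\sc Spread}. Initial tokens are born in step $0$. The root of a token is
found by following parents, and all ancestors of a high token are high.

\begin{lemma}\label{lem:step}
A step of capacity $K\le p$ takes $O(Km\log m)$ time. It is safe unless some port of the new state
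holds $K$ high tokens. If all tokens have the same label, it is always safe.
\end{lemma}

\begin{proof}
A high offer $(i,s',y')$ is the image of a seed under a walk in $B$, and $y'>x^*_{s'}\ge a_{s'}$.
By Lemma~\ref{lem:spread}(b), it is met or $s'$ holds $K$ tokens of value at least $y'$. These
tokens are high. If there is only one label, they also meet the offer.
\end{proof}

\paragraph{The cycle check.}
After $t$ steps, we take each token of the final state and follow its chain of parents until a
port repeats or the root is passed. Suppose a port $s$ repeats, with an earlier token of value $y$
and a later token of value $y'$. The hops between them form a closed walk $C$ with $f_C(y)=y'$,
and we find $\gamma_C$ by multiplying the stored gains. If $y'>y$ and $\gamma_C>1$, we report the
earlier token. A chain has at most $t+1$ tokens, so the whole check takes $O(pKt)$ time.

The next lemma is the second observation from the start of this section.

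\begin{lemma}\label{lem:cycle}
The cycle check reports only high tokens. Suppose that a label has a high initial token, goes
through $t\ge1$ safe steps, and never has a token above a ceiling. Then it holds more than $t$
tokens at the end, or the cycle check reports a token with this label.
\end{lemma}

\begin{proof}
If $\gamma_C>1$, then $f_C(y)-y$ is increasing in $y$, and it is at most $0$ at $x^*_s$. So
$f_C(y)>y$ implies $y>x^*_s$. This proves the first statement. For the second we consider only
tokens with the given label, and we establish three claims.

\emph{(i) A port that has a high token before a step has one of at least the same value after it.
If the latter is born in this step, its value is strictly larger.} The offer along the empty hop
is high, so it is met. A token of equal value is the old token.

\emph{(ii) A high token is born in every step.} Suppose this fails in some step. By (i), the high
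tokens are the same before and after that step, and there is at least one. Let $U$ be the set of
their ports, and let $y_s$ be the value at $s\in U$. For $s\in U$ we have $x^*_s<y_s\le h_s$, so
Lemma~\ref{lem:hop} gives a nonempty tight hop $W_s$ from $s$ to a port $\pi(s)$. The offer along
$W_s$ is high and is therefore met. Thus $\pi(s)\in U$ and $f_{W_s}(y_s)\le y_{\pi(s)}$. Going
around a cycle of $\pi$ gives a nonempty tight closed walk $C$ at some $s\in U$ with
$f_C(y_s)\le y_s$. But Lemma~\ref{lem:tight}(b) gives
$f_C(y_s)-x^*_s=\gamma_C(y_s-x^*_s)>y_s-x^*_s$, a contradiction.

\emph{(iii) The parent of a high token $X$ born in step $k\ge1$ was born in step $k-1$.} Otherwise
$k\ge2$, and the parent was already present before step $k-1$. It made the same high offer in that
step, and the offer was met. So before step $k$ the port of $X$ had a high token with value at
least that of $X$. This contradicts (i).

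By (ii) and (iii), there is a chain of high tokens $X_0,\dots,X_t$ in which $X_k$ is born in step
$k$ and is the parent of $X_{k+1}$. If their ports are distinct, then by (i) the label holds at
least $t+1$ tokens at the end. Otherwise the check that starts from $X_t$ finds two of them at one
port $s$. Their values satisfy $x^*_s<y<y'$ by (i), and the closed walk $C$ between them satisfies
\[
 \gamma_C\,(y-x^*_s)=y'-f_C(x^*_s)\ge y'-x^*_s>y-x^*_s .
\]
Hence $\gamma_C>1$, and a token is reported.
\end{proof}

With a single label, the same tools give {\sc Test}. This is a version of the procedure
of~\cite{AS80} in which hops take the place of edges.

\begin{algorithm}[H]
\caption{{\sc Test}}\label{alg:test}
Input: values $z_s$ at some of the ports
\begin{algorithmic}[1]
\State start with the state of capacity $1$ that has a token $(0,s,z_s)$ for each given value
\State perform $p$ steps; if at any time, including the start, a token is above its ceiling,
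 {\bf return} the port of its root
\State run the cycle check; if it reports a token, {\bf return} the port of its root
\State {\bf return} ``no high value''
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:test}
Algorithm~\ref{alg:test} runs in $O(pm\log m)$ time. If some $z_s$ is high, it returns a port with a
high value. Otherwise it returns ``no high value''.
\end{lemma}

\begin{proof}
A returned port carries the root of a high token, so its value is high. Conversely, suppose that
some $z_s$ is high and that no token ever exceeds its ceiling. All $p$ steps are safe by
Lemma~\ref{lem:step}, and the single label holds at most $p$ tokens. By Lemma~\ref{lem:cycle}, a
token is reported. The steps take $O(pm\log m)$ time and the cycle check takes $O(p^2)$ time.
\end{proof}

\subsection{From Ports to All Vertices}\label{sec:allvertices}

\begin{proof}[Proof of Lemma~\ref{lem:locate}]
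Let $\xi$ be the value queried at a vertex $v$. It is low if $\xi<a_v$ and high if $\xi>b_v$. In the
remaining case we run {\sc Spread} with $K=1$ and the single seed $(0,v,\xi)$. Let $y_w$ be the
value kept at $w$, or $a_w$ if there is none. Then $y\ge a$ and $y_v=\xi$.

The vector $y$ solves $B$. Indeed, let $e=(u,w)\in B$. If $u$ keeps nothing, then
$f_e(y_u)=f_e(a_u)\le a_w\le y_w$. If $u$ keeps a value, then either $f_e(y_u)<a_w$, or
$f_e(y_u)\le y_w$ by Lemma~\ref{lem:spread}.

We claim that $\xi$ is low if and only if $y_s$ is low at every port $s$. If $\xi$ is low, then
$y\le x^*$ by Lemma~\ref{lem:spread}(a) and $a\le x^*$. Conversely, suppose that $y_s\le x^*_s$ at
every port. The coordinatewise maximum of $y$ and $x^*$ solves $B$. It also solves $N$, since it
equals $x^*$ at the tails of these edges and is at least $x^*$ at their heads. As $x^*$ is the
greatest solution of $G$, we get $y\le x^*$, so $\xi$ is low.

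Doing this for all queried values takes $O(nm\log m)$ time and gives a list of at most $n$ values at
each port. We sort the lists and run one binary search per port, all at the same time, to find the
high values in every list. This uses $O(\log m)$ location queries at the ports. By
Lemma~\ref{lem:ports} they take $O(mp^{4/3}\log^2m)$ time.
\end{proof}

\section{Computing the Greatest Solution from Location Queries}\label{sec:trees}

In this section we prove Lemma~\ref{lem:solve}. As in~\cite{Megiddo83b,CM94}, we simulate a parallel
shortest path algorithm and resolve all comparisons of one parallel step together. The algorithm we
simulate, including its search over Euler tours, is due to Lifshitz~\cite{Lifshitz26}. His theorem
is stated for additive edge weights, while our walks compose affine maps, so we give the argument
in the form we need.

\begin{lemma}\label{lem:compare}
Suppose that each vertex $s$ has a collection of sets of affine maps with real slopes and with
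intercepts in $L$, and that the sets have total size $O(mn)$. With $O(\log m)$ location queries and
$O(mn\log m)$ additional time we can find, for every $s$ and every set of $s$, all maps in the set
that are largest at $x^*_s$.
\end{lemma}

\begin{proof}
Compute the upper envelope of each set. Its breakpoints lie in $L$. For each $s$, sort the
breakpoints of all its sets. By simultaneous binary searches, find for each $s$ the largest low
breakpoint $\beta$, if there is one. Since $x^*_s\in L$, we have $x^*_s=\beta$ exactly when
$\beta+\eps^2$ is high, and one more query decides this for all $s$. Now we know either $x^*_s$
itself or an open interval that contains $x^*_s$ and no breakpoint. In the second case the largest
maps of a set are the same throughout the interval. In both cases it is enough to evaluate the maps
at one known point.
\end{proof}

Let $d(s,u)$ be the least number of edges on a tight walk from $s$ to $u$, or $\infty$ if there is
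no such walk. A tight walk with $d(s,u)$ edges is \emph{shortest}. Among walks $W$ from $s$ to $u$,
we prefer a larger value of $f_W(x^*_s)$, and then fewer edges. By~\eqref{eq:walk}, a shortest tight
walk is preferred to every walk that is not a shortest tight walk. Lemma~\ref{lem:compare} lets us
pick a preferred walk from each of many sets at once.

\begin{definition}[{\bf $k$-Correct Trees}]
For each vertex $s$, let $T_s$ be an out-tree in $G$ with root $s$, not necessarily spanning. The
trees are \emph{$k$-correct} if, whenever $d(s,u)\le k$, the tree $T_s$ contains $u$ and its path to
$u$ is a shortest tight walk.
\end{definition}

We obtain $1$-correct trees by choosing a preferred edge from each $s$ to each out-neighbor
$u\ne s$. This takes one application of Lemma~\ref{lem:compare}.

To double $k$, we first compute the map and the length of every path from a root in its tree. We
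also list the Euler tour of each tree, in which a vertex occurs once on arrival and once after each
child. We halve each tour recursively into intervals. The \emph{top} of an interval is its
shallowest vertex. It occurs in the interval and is an ancestor of all vertices in the interval
(including itself). This preparation takes $O(n^2)$ time.

Fix a source $s$, and call the vertices at depth exactly $k$ in $T_s$ its \emph{sites}. For a site
$r$ and a vertex $u\in T_r$, the \emph{route} $(r,u)$ follows $T_s$ from $s$ to $r$ and then $T_r$
from $r$ to $u$. Its map, its length and its last edge are available in constant time.
Algorithm~\ref{alg:double} is run for all sources in lockstep.

\begin{algorithm}[H]
\caption{Doubling step for a source $s$ (after Lifshitz~\cite{Lifshitz26})}\label{alg:double}
\begin{algorithmic}[1]
\State make the whole Euler tour of $T_r$ an active interval, for each site $r$
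\For{$\lceil\log_2 (2n)\rceil+1$ iterations}
 \For{each vertex $u$ that is the top of an active interval}
  \State among the sites $r$ of these intervals, let the one with a preferred route $(r,u)$
   \emph{win} at $u$, breaking ties by the smallest index
  \State discard the active intervals with top $u$ that belong to other sites
 \EndFor
 \State replace each active interval of length at least two by its halves
\EndFor
\State for each $u\ne s$, take a preferred walk among the winning route to $u$ in the last iteration
 and the path to $u$ in $T_s$, where these exist; make its last edge the parent edge of
 $u$\label{st:parent}
\State let the new tree consist of the vertices whose parent edges lead back to $s$
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:double}
Algorithm~\ref{alg:double} turns $k$-correct trees into $2k$-correct trees. For all sources together
it uses $O(\log^2m)$ location queries and $O(mn\log^2m)$ additional time.
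\end{lemma}

\begin{proof}
Fix $s$. The intervals that survive at a vertex $u$ in one iteration are disjoint parts of one tour,
and each contains an occurrence of $u$. So their number is at most one more than the out-degree of
$u$. Hence at most $2(n+m)$ intervals are ever active. Each iteration, and also
line~\ref{st:parent}, is therefore one application of Lemma~\ref{lem:compare} for all sources. This
gives the stated bounds.

Now let $k<d(s,u)\le 2k$. Among the vertices that occur after exactly $k$ edges on some shortest
tight walk from $s$ to $u$, let $r$ have the smallest index. By $k$-correctness, $r$ is a site,
$u\in T_r$, and the route $(r,u)$ is a shortest tight walk. So is its prefix $(r,w)$, for every
ancestor $w$ of $u$ in $T_r$. Suppose that a site $r'$ beats $r$ at such a vertex $w$. Then $(r',w)$
is also a shortest tight walk, and $r'$ has a smaller index than $r$. Continuing it along $T_r$ to
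$u$ contradicts the choice of $r$. Thus an interval of the tour of $T_r$ that contains $u$ is never
discarded. In the last iteration all intervals have length one, so $r$ wins at $u$.

If $1\le d(s,u)\le k$, the old tree path is a shortest tight walk. So line~\ref{st:parent} picks a
shortest tight walk whenever $1\le d(s,u)\le2k$. The parent edge of such a vertex $u$ is then tight
and comes from a vertex $u'$ with $d(s,u')=d(s,u)-1$. By induction on $d(s,u)$, the new trees are
$2k$-correct.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:solve}]
After $\lceil\log_2n\rceil$ doublings the trees are $n$-correct. This takes $O(\log^3m)$ queries and
$O(mn\log^3m)$ time.

For each edge $e=(u,s)$ with $u\in T_s$, let $C$ be the closed walk that follows $T_s$ to $u$ and
returns by $e$. If $\gamma_C>1$, then $f_C(x^*_s)\le x^*_s$ gives $x^*_s\le c_C/(1-\gamma_C)$. Let
$y_s$ be the smallest of these bounds at $s$; the upper box loop supplies at least one. Then
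$y\ge x^*$. If $s$ lies on a tight cycle, let $e$ be the edge by which that cycle enters $s$. The
corresponding walk $C$ exists and is tight, so $y_s=x^*_s$ by Lemma~\ref{lem:tight}(b).

Finally we perform $n$ rounds, each of which replaces all the $y_u$ simultaneously by
$\min\{y_u,\min_{e=(u,v)}f_e^{-1}(y_v)\}$. This takes $O(mn)$ time and preserves $y\ge x^*$. By
Lemma~\ref{lem:tight}(a), every vertex has a tight path with fewer than $n$ edges to a tight cycle.
Hence $y=x^*$ at the end.
\end{proof}

\section{Conclusion}\label{sec:concl}

We have shown that 2VPI systems, and with them DMDPs with arbitrary discounts, can be solved
deterministically in $O(mn^{5/4}\log^5m)$ strongly polynomial time. This improves the
$O(mn^2\log m)$ bound of~\cite{HN94}. The improvement rests on a deterministic procedure that
locates values at $p$ ports in $\Ot(mp^{4/3})$ time.

The main remaining question is whether $\Ot(mn)$ time can be achieved deterministically. Location at
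the ports is the only obstacle in our algorithm: a bound of $\Ot(mp^{\kappa})$ with $\kappa\ge1$ in
Lemma~\ref{lem:ports} would give $\Ot(mn^{2-1/\kappa})$ overall. It would also be useful to produce,
within our time bound, an infeasibility certificate of the kind described by
Shostak~\cite{Shostak81}. Our algorithm decides infeasibility without constructing one.

\end{document}
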